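\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}

\title{Expansion and cutoff on the symmetric group from a few random involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Draw $k$ independent fixed point free involutions, or $k$ independent uniform permutations, and run the random walk on $S_n$ that they generate. This paper shows that $k=O(\log\log n)$ generators give an expander with high probability. The Alon--Roichman theorem requires order $n\log n$ of them. The walk has cutoff at the counting bound $\log_k(n!)$ already when $k$ grows faster than every power of $\log\log n$. For each $\varepsilon>0$, a bounded number of random permutations expand on tuples of length $n^{1-\varepsilon}$ and give diameter at most $n^{1+\varepsilon}$. One step of the proof holds for every finite group: in a nontrivial irreducible representation of dimension $N$, an average of $O(\log\log N)$ random elements has small norm. This order is optimal.
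\end{abstract}

\section{Introduction}

This paper asks how many random involutions are needed to shuffle $n$ cards at the best possible rate. In the involution walk of Bernstein \cite{Bernstein}, every step draws a new perfect matching of the cards and swaps each matched pair with probability $1-p$. Bernstein proved that order $\log n$ steps are needed for fixed $\frac12\le p<1$, and Teyssier \cite{Teyssier} has since found the cutoff and its profile. For $p=0$, Lulov \cite{Lulov} showed that three steps suffice, up to parity. These results depend on the step being invariant under conjugation, so that the eigenvalues are averages of character ratios.

Suppose instead that $k$ involutions are drawn once, and the walk may only use these. The invariance is then lost. For fixed $p>0$ a card is fixed by all the generators with probability $p^k$, so order $\log n$ of them are needed just to move every card. Very few generators can only work for $p=0$, which is the case treated here. The same proof covers uniformly random permutations. Whether a few of those generate an expander is a long-standing problem; see \cite{Kassabov,Lubotzky}.

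The main result is Theorem \ref{thm:main}. Let $T_\lambda$ be the Fourier transform of one step at the representation $\lambda$, and let $\psi_\lambda$ be the corresponding eigenvalue of the walk that draws a new generator at each step. For $2\le k\le n^{\log n}$, with probability tending to one,
\[
\|T_\lambda\|\le|\psi_\lambda|+C\sqrt{\frac{\log\log n+\log k}{k}}\qquad\text{for all }\lambda\text{ simultaneously.}
\]
Outside the trivial and sign representations, $\psi_\lambda$ tends to zero uniformly. Hence $O(\log\log n)$ random generators give an expander. Once $k$ grows faster than every power of $\log\log n$, the last term is $k^{-1/2+o(1)}$, and Theorem \ref{thm:cutoff} deduces cutoff at $\log_k(n!)$. For bounded $k$, Theorems \ref{thm:tuples} and \ref{thm:diam} show that $O(\log(1/\varepsilon))$ random permutations expand on tuples of length $n^{1-\varepsilon}$ and give diameter at most $n^{1+\varepsilon}$. Expansion of the whole Cayley graph for bounded $k$ is not proved.

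Alon and Roichman \cite{AR} showed that $O(\log|G|)$ random elements make any finite group $G$ an expander; see also \cite{LR}. For $S_n$ this is $O(n\log n)$, the best earlier bound known to the author. Kassabov \cite{Kassabov} constructed special generating sets of bounded size that expand. Two random elements are known to expand in simple groups of Lie type of bounded rank \cite{BG,BGGT}. Those proofs use that every nontrivial representation has dimension at least a fixed power of $|G|$, which is far from true for alternating groups.

Aldous and Diaconis \cite{AD} conjectured cutoff for random walks with random generators. Dou and Hildebrand \cite{DH} proved it when $k$ exceeds every power of $\log|G|$, which for $S_n$ means every power of $n$. Hermon and Olesker-Taylor \cite{HO} treated abelian groups. For two random permutations, Helfgott, Seress and Zuk \cite{HSZ} bounded the diameter by $n^2(\log n)^{O(1)}$ and the mixing time by $n^3(\log n)^{O(1)}$. Expansion on tuples of fixed length is due to Friedman, Joux, Roichman, Stern and Tillich \cite{FJRST}, and the optimal constant was found in \cite{CGTV}. Cassidy \cite{Cassidy} obtained the optimal constant for tuples of length $n^\alpha$, with $\alpha$ a small constant.

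The proof has two parts. The first adds the generators one at a time and counts large eigenvalues. A subspace of relative dimension $h$ overlaps a random translate of itself in relative dimension about $h^2$. As a result, raising the threshold slightly squares the proportion of eigenvalues above it. In dimension $N$, no eigenvalue is left after $O(\log\log N)$ squarings. This gives Theorem \ref{thm:one}, which holds in every finite group. Wigderson had conjectured that boundedly many random elements suffice for one irreducible representation. Lovett, Moore and Russell \cite{LMR} disproved this with a lower bound of order $\log\log|G|$, which Theorem \ref{thm:one} matches.

The second part is special to $S_n$, and supplies a very small starting value of $h$. Exposing trajectories shows that short words in random permutations have few fixed points \cite{BroderShamir,Eberhard}. Here this is extended to words of length almost $n$ that are built in levels, each level using new generators only a few times. A poorly expanding set is shown to contain the endpoints of very many such words, and so it must be large.

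Section \ref{sec:background} fixes notation and recalls the character bound that is used. Section \ref{sec:one} treats a single representation. Section \ref{sec:words} constructs the words, and Section \ref{sec:small} applies them to small sets. Section \ref{sec:eig} joins the two parts. Section \ref{sec:mix} gives the bounds on mixing and diameter, and Section \ref{sec:conj} states what is left unproved.

\section{Background}\label{sec:background}

Let $k\ge2$ and let $g_1,\dots,g_k$ be independent. In the \emph{involution model}, $n$ is even and each $g_i$ is a uniform fixed point free involution. In the \emph{permutation model}, each $g_i$ is uniform on $S_n$. Statements apply to both models unless one is named. Logarithms are natural, constants are absolute unless indicated, and ``with high probability'' refers to $n\to\infty$. Throughout,
\[ b=\log(2k+1). \]

Let $\Gamma$ be the free product of $k$ groups of order two in the involution model, and the free group of rank $k$ in the permutation model. Its generators are also written $g_i$. A \emph{letter} is a generator or its inverse, so there are $k$ or $2k$ letters. A word is \emph{reduced} if no letter is followed by its inverse. There are at most $e^{bt}$ words of length at most $t$. Words act on $[n]$ on the right through the random permutations, and $\fix(w)$ is the number of fixed points of $w$.

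For a partition $\lambda$ of $n$, let $\rho_\lambda$ be the irreducible unitary representation, $\chi_\lambda$ its character and $d_\lambda$ its dimension. Put $D_\lambda=\log d_\lambda$, and define
\[
\Sigma_i=\frac12\sum_{j\le i}(g_j+g_j^{-1})\in\mathbb R[\Gamma],\qquad T_\lambda=\frac1k\rho_\lambda(\Sigma_k).
\]
The step distribution $P$ of the walk is the image of $\Sigma_k/k$ in $S_n$, and its eigenvalues are those of the matrices $T_\lambda$. By Schur's lemma, $\E T_\lambda=\psi_\lambda I$. In the involution model $\psi_\lambda=\chi_\lambda(2^{n/2})/d_\lambda$. In the permutation model $\psi_\lambda=0$ for $\lambda\ne[n]$.

In the permutation model, let $U_t$ be uniform on $S_n$. In the involution model the parity at time $t$ is determined, and $U_t$ is uniform on the permutations of sign $(-1)^{tn/2}$.

\begin{proposition}[Diaconis--Shahshahani \cite{DS}]\label{prop:ubl}
\[ 4\|P^{*t}-U_t\|_{TV}^2\le\sum_\lambda d_\lambda^2\|T_\lambda\|^{2t}, \]
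where the sum omits $[n]$, and in the involution model also $[1^n]$.
\end{proposition}

\begin{proposition}[M\"uller--Schlage-Puchta {\cite[Theorem B]{MSP}}]\label{prop:char}
There is $c_0>0$ such that for all large $n$, all $\lambda$ and all $\sigma\in S_n$,
\[
\frac{|\chi_\lambda(\sigma)|}{d_\lambda}\le\left(\frac{\max(\fix(\sigma),1)}{n}\right)^{c_0D_\lambda/\log n}.
\]
\end{proposition}

In particular, $|\psi_\lambda|\le d_\lambda^{-c_0}$. Recall also that $d_\lambda\ge n-1$ whenever $d_\lambda>1$ and $n\ge5$. The next lemma handles union bounds over $\lambda$. Its second assertion is due to Liebeck and Shalev \cite{LS}.

\begin{lemma}\label{lem:count}
As $n\to\infty$, $\sum_{d_\lambda>1}e^{-11\sqrt{D_\lambda}}\to0$. Consequently $\sum_{d_\lambda>1}d_\lambda^{-s}\to0$ for each fixed $s>0$.
\end{lemma}
\begin{proof}
Let $m=n-\max(\lambda_1,\lambda_1')$. Filling the diagram one antidiagonal at a time, in any order within each, gives a standard tableau. Since $j!\ge2^{j-1}$, this shows $d_\lambda\ge2^{n-v}$, where $v$ is the number of nonempty antidiagonals. A box $(i,j)$ with $i,j\ge2$ has $i+j-1\le n/2+1$, because $ij\le n$. Hence $v\le\max(n-m,n/2+1)$, and $D_\lambda\ge m/5$ for $n\ge6$.

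At most $2e^{3\sqrt m}$ partitions have a given $m$, so $\sum_\lambda e^{-10\sqrt{D_\lambda}}$ is bounded. Both assertions now follow from $D_\lambda\ge\log(n-1)$.
\end{proof}

\section{Eigenvalues in One Representation}\label{sec:one}

This section works with $N\times N$ matrices and the normalized trace $\tau=\tr/N$. For Hermitian $X$, let $\cN(X,E)$ be the proportion of its eigenvalues that are greater than $E$. Projections are orthogonal.

\begin{definition}
Let $0<a\le1$. A random Hermitian matrix $H$ is \emph{$a$-spread} if $\|H\|\le1$ and
\[ \E\,\tau\big((QHQ)^2\big)\le2\tau(Q)^{1+a} \]
for every fixed projection $Q$.
\end{definition}

\begin{lemma}\label{lem:spread}
Let $\rho$ be an irreducible unitary representation of a finite group, let $|\omega|=1$, and let $H$ be the Hermitian part of $\omega\rho(g)$. If $g$ is uniform, then $H$ is $1$-spread. If $g$ is a uniform fixed point free involution in $S_n$ and $n$ is large, then $H$ is $a$-spread for an absolute constant $a>0$.
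\end{lemma}
\begin{proof}
Taking the Hermitian part does not increase the Hilbert--Schmidt norm, so
\[ \tau\big((QHQ)^2\big)\le\tau\big(Q\rho(g)Q\rho(g)^*\big). \]
For uniform $g$ the right side has mean $\tau(Q)^2$, by Schur's lemma.

For involutions, fix an even $t\ge3/c_0$. By Fourier inversion and Lemma \ref{lem:count}, a product of $t$ independent involutions has density at most $\sum_\lambda d_\lambda^2|\psi_\lambda|^t\le3$ with respect to the uniform distribution. Let $\Phi(X)=\E\rho(g)X\rho(g)^*$. The right side of the last display is nonnegative, so $\tau(Q\Phi^t(Q))\le3\tau(Q)^2$. The map $\Phi$ is self-adjoint for the Hilbert--Schmidt inner product. For $Q\neq0$, Jensen's inequality for its spectral measure gives
\[
\frac{\tau(Q\Phi(Q))}{\tau(Q)}\le\left(\frac{\tau(Q\Phi^t(Q))}{\tau(Q)}\right)^{1/t}\le2\tau(Q)^{1/t}.\qedhere
\]
\end{proof}

The next two results move a threshold as the summands are added. This resembles the barrier method of \cite{BSS}, but a whole ladder of thresholds is followed at once.

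\begin{lemma}\label{lem:step}
Let $X,H$ be Hermitian with $\|H\|\le1$, and let $0<\eta\le1$. If $Q$ is the spectral projection of $X$ for $(E-2/\eta,E]$, then
\[ \cN(X+H,E+2\eta)\le\cN(X,E)+\eta^{-2}\tau\big((QHQ)^2\big). \]
\end{lemma}
\begin{proof}
Let $V$ be spanned by the eigenvectors of $QHQ$ in the range of $Q$ whose eigenvalues are at most $\eta$. Let $V'$ be the spectral subspace of $X$ for $(-\infty,E-2/\eta]$. The codimension of $V\oplus V'$ is at most $N$ times the right side of the claimed bound.

For $v\in V$ and $v'\in V'$, both $\langle v,v'\rangle$ and $\langle v,Xv'\rangle$ vanish. Therefore
\begin{align*}
\langle v+v',(X+H)(v+v')\rangle
&\le E|v|^2+(E-2/\eta)|v'|^2+\eta|v|^2+2|v||v'|+|v'|^2\\
&\le(E+2\eta)|v+v'|^2,
\end{align*}
using $2|v||v'|\le\eta|v|^2+|v'|^2/\eta$. The min-max principle finishes the proof.
\end{proof}

\begin{proposition}\label{prop:ladder}
Let $H_1,\dots,H_k$ be independent and $a$-spread, and put $X_i=H_1+\dots+H_i$. Let $E\ge0$ and $0<h<1$. Let $u$ be a positive integer with $(1+a/2)^u\log(1/h)>\log N$. Then
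\[
\Prob\Big(\max_{i\le k}\cN(X_i,E)\le h\ \text{ and }\ \cN\big(X_k,E+4\sqrt{uk}\big)>0\Big)\le2k^3h^{a/2}.
\]
\end{proposition}
\begin{proof}
Since $\|X_k\|\le k$, assume $u\le k$. Put $X_0=0$ and
\[
\eta=\sqrt{u/k},\qquad E_{i,s}=E+2\eta i+2s/\eta,\qquad\nu_{i,s}=\cN(X_i,E_{i,s}),\qquad h_s=h^{(1+a/2)^s}.
\]
Let $Q_{i,s}$ be the spectral projection of $X_i$ for $(E_{i,s},E_{i,s+1}]$. It is independent of $H_{i+1}$, and $\tau(Q_{i,s})\le\nu_{i,s}$. Lemma \ref{lem:step} gives
\[ \nu_{i+1,s+1}\le\nu_{i,s+1}+k\,\tau\big((Q_{i,s}H_{i+1}Q_{i,s})^2\big). \]
Also $\nu_{0,s+1}=0$. So on the event $\max_i\nu_{i,s}\le h_s$,
\[
\max_i\nu_{i,s+1}\le Y_s:=k\sum_{i<k}\mathbf 1_{\{\nu_{i,s}\le h_s\}}\,\tau\big((Q_{i,s}H_{i+1}Q_{i,s})^2\big).
\]
Conditioning the $i$th term on $H_1,\dots,H_i$ gives $\E Y_s\le2k^2h_s^{1+a}$. By Markov's inequality, $\Prob(Y_s>h_{s+1})\le2k^2h^{a/2}$.

Exclude these events for $s=0,\dots,u-1$. If $\max_i\cN(X_i,E)\le h$, induction on $s$ then gives $\nu_{k,u}\le h_u<1/N$, so $\nu_{k,u}=0$. Finally, $E_{k,u}=E+4\sqrt{uk}$.
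\end{proof}

\begin{theorem}\label{thm:one}
Let $H_1,\dots,H_k$ be independent and $a$-spread, with $\E H_i=\psi I$. For $0<\delta\le\frac12$, with probability at least $1-\delta$,
\[
\Big\|\frac1k\sum_iH_i\Big\|\le|\psi|+C_a\sqrt{\frac{\log\log(3N)+\log(k/\delta)}{k}}.
\]
In particular, let $\rho$ be a nontrivial irreducible unitary representation of dimension $N$ of any finite group, and let the $g_i$ be independent and uniform. Then $\|\frac1k\sum_i\rho(g_i)\|$ obeys this bound with $\psi=0$ and an absolute constant.
\end{theorem}
\begin{proof}
The starting estimate is that of Ahlswede and Winter \cite{AW}. For $z\ge0$, convexity gives
\[ \E e^{zH_i}\preceq(\cosh z+\psi\sinh z)I\preceq e^{z|\psi|+z^2/2}I. \]
By the Golden--Thompson inequality, $\E\tau(e^{zX_i})\le e^{k(z|\psi|+z^2/2)}$ for $i\le k$. Hence $\E\cN(X_i,k|\psi|+x)\le e^{-x^2/(2k)}$ for $x\ge0$.

Take $h=(\delta/(8k^3))^{2/a}$ and $x^2=2k\log(4k/(h\delta))$. Then $\max_i\cN(X_i,k|\psi|+x)\le h$ except with probability $\delta/4$. Apply Proposition \ref{prop:ladder} with the least positive integer $u$ such that $(1+a/2)^u>\log N$. Except with total probability $\delta/2$, the largest eigenvalue of $X_k$ is at most $k|\psi|+x+4\sqrt{uk}$. The same holds for $-X_k$, which proves the bound. For the last assertion, use Lemma \ref{lem:spread} with $\omega=1$ and $\omega=\sqrt{-1}$.
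\end{proof}

\section{Words with Few Fixed Points}\label{sec:words}

This section finds long words that move nearly every point. Consider an expression
\begin{equation}\label{eq:word}
w=u_0y_1u_1y_2\cdots y_su_s,\qquad s\ge1,
\end{equation}
in which the $y_i$ are letters. As in work on words with constants \cite{ST}, call an index $1\le i<s$ \emph{critical} if $y_{i+1}=y_i^{-1}$. The following lemma adapts the exposure argument of \cite{BroderShamir,Eberhard}.

\begin{lemma}\label{lem:word}
Let the $u_i$ in \eqref{eq:word} be fixed permutations, and let $f\ge0$. Suppose there is at most one critical index $i$, and that $\fix(u_i)\le f$ for it. Then for every integer $m\ge1$,
\[ \Prob\big(\fix(w)>6f+12ms^2\big)\le e^{-m}. \]
\end{lemma}
\begin{proof}
Assume $4ms\le n$, since otherwise the event is empty. Choose $m$ independent uniform points of $[n]$. Follow them through $w$ one after another, revealing values of the generators only when needed. This makes at most $ms$ queries of the form ``what is $xy$?'', with $x$ a point and $y$ a letter. Call a point \emph{used} once it has been the input or the answer of a query. At most $2ms$ points are ever used. A query is \emph{fresh} if neither it nor its reverse has already been answered. Given the past, the answer to a fresh query is uniform on at least $n-2ms\ge n/2$ points.

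Condition on the earlier trajectories and consider the next one. Its first query is fresh except with probability $2ms/n$. Suppose its $i$th query is fresh and has answer $x$. The next query has input $xu_i$, and can fail to be fresh in only two ways. Either $xu_i$ was used before $x$ was revealed, which has probability at most $4ms/n$, or $i$ is critical and $xu_i=x$, which has probability at most $2f/n$. If the last query is fresh, the trajectory ends at its starting point with probability at most $2/n$.

Adding these up, the conditional probability of a return is at most $(2f+4ms^2)/n$. Hence $\E[\fix(w)^m]\le(2f+4ms^2)^m$, and Markov's inequality applies.
\end{proof}

Fix an integer $J\ge1$, which may depend on $n$. Put $\ell=13J$ and $r_0=L_0=1$. For $1\le j\le J$, put
\[ \theta_j=(3/4)^j,\qquad r_j=\lceil n^{\theta_j/3}\rceil,\qquad L_j=r_1\cdots r_j. \]
Since $\theta_1+\dots+\theta_j=3(1-\theta_j)$,
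\begin{equation}\label{eq:L}
L_j\ge n^{1-\theta_j},\qquad L_jr_j^2\le2^{j+2}n^{1-\theta_j/3}.
\end{equation}

\begin{definition}\label{def:R}
Let $\cR_{-1}=\emptyset$. For $0\le j\le J$, let $\cR_j$ consist of the elements of $\Gamma$ that have an expression \eqref{eq:word} with these properties:
\begin{enumerate}
\item the $u_i$ are words, and no generator occurs both in some $u_i$ and among $y_1,\dots,y_s$;
\item $s\le s_j:=8\ell r_j$, and the total length is at most $\ell_j:=2\cdot8^j\ell L_j$;
\item there is at most one critical index $i$, and $u_i\in\cR_{j-1}$ for it.
\end{enumerate}
Write $\cR=\cR_0\cup\dots\cup\cR_J$.
\end{definition}

From now on $A$ is a sufficiently large absolute constant.

\begin{proposition}\label{prop:free}
Suppose that
\begin{equation}\label{eq:J}
n^{\theta_J/6}\ge A^Jb.
\end{equation}
Then with high probability every $w\in\cR$ has $\fix(w)\le n^{1-\theta_J/6}$.
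\end{proposition}
\begin{proof}
Put $m_j=\lceil2b\ell_j+\log n\rceil$, $f_{-1}=0$ and $f_j=6f_{j-1}+12m_js_j^2$. An expression at level $j$ is a word with the positions of the $y_i$ marked, so there are at most $e^{2b\ell_j}$ of them. For each one, condition on the generators that occur in the $u_i$. If there is no critical index, or if its coefficient $u_i$ has at most $f_{j-1}$ fixed points, Lemma \ref{lem:word} gives $\fix(w)\le f_j$ except with probability $e^{-m_j}$.

By a union bound and induction on $j$, every $w\in\cR_j$ has $\fix(w)\le f_j$, except with probability $(J+1)/n$. This tends to zero, since \eqref{eq:J} implies $J=O(\log n)$. By \eqref{eq:L} and $r_j^2\log n=O(n^{3/4})$, there is an absolute $C$ with $m_js_j^2\le C^Jb\,n^{1-\theta_J/3}$ for all $0\le j\le J$. So $f_J\le A^Jb\,n^{1-\theta_J/3}$, and \eqref{eq:J} completes the proof.
\end{proof}

A nonempty reduced word of length at most $n^{1/4}$ lies in $\cR_1$, with all $u_i$ empty. So for $k\le n^{\log n}$, the case $J=1$ shows that with high probability
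\begin{equation}\label{eq:short}
\fix(w)\le n^{7/8}\quad\text{for all }w\in\Gamma\setminus\{1\}\text{ of length at most }n^{1/4}.
\end{equation}

\section{Expansion of Small Sets}\label{sec:small}

This section is deterministic. Let $\Gamma$ act coordinatewise on $\Omega=[n]^q$, for some $q\ge1$. Fix integers $1\le r_j'\le r_j$ for $1\le j\le J$. Put $L_0'=1$, $L_j'=r_1'\cdots r_j'$ and $L=L_J'$. Call $\xi\in\Omega$ \emph{good} if it is fixed by no element of $\cR$ of length at most $2\cdot8^J\ell L$.

Put $\kappa=1024(J+1)$. Call a nonempty set $F\subset\Omega$ \emph{dense} if each $\xi\in F$ has at least $\kappa$ letters $y$ with $\xi y\in F$. The aim is to show that a dense set of good tuples is very large. The method is to pass to subgraphs of large minimum degree and count paths in them, as Erschler \cite{Erschler} does for wreath products.

\begin{lemma}\label{lem:color}
Let $F$ be dense. There are disjoint sets of generators, called colors $0,\dots,J$, and subsets $F_0,\dots,F_J$ of $F$ with the following properties. Each $\xi\in F_j$ has at least three letters $y$ of color $j$ with $\xi y\in F_j$. The set $F'=F_0\cap\dots\cap F_J$ has $|F'|\ge2^{-4J-5}|F|$.
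\end{lemma}
\begin{proof}
An \emph{arc} at $\xi\in F$ is a pair $(\xi,y)$, with $y$ a letter and $\xi y\in F$. Put $J'=4(J+1)$, and color the generators independently and uniformly with $J'$ colors. Each $\xi\in F$ has $128J'$ arcs that use distinct generators. By Chebyshev's inequality, a given color receives fewer than $64$ of these with probability at most $1/32$. Call $\xi$ \emph{balanced} if at least half the colors receive $64$ or more. This fails with probability at most $1/16$. Fix a coloring for which at most $|F|/16$ points are unbalanced.

For each color $c$, start from $F$ and repeatedly delete a point that has at most two arcs of color $c$ into the current set. Let $F_c$ be what remains. Counting reversed arcs, each deletion removes at most four arcs of color $c$. Call an arc $(\xi,y)$ of color $c$ \emph{stray} if $\xi\notin F_c$. There are at most $4J'|F|$ stray arcs in all, so at most $|F|/4$ points have more than $16J'$ of them.

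Thus at least half the points are balanced and have at most $16J'$ stray arcs. Such a point lies in $F_c$ for at least $J'/2-16J'/64=J+1$ colors $c$. There are at most $2^{J'}$ sets of $J+1$ colors, so one of them serves at least $2^{-J'-1}|F|$ points.
\end{proof}

\begin{proposition}\label{prop:dense}
A dense set $F$ of good tuples has $|F|\ge9^L$.
\end{proposition}
\begin{proof}
Take the colors and the set $F'$ from Lemma \ref{lem:color}. Put $\alpha=2^{-4J-5}/(J+1)$, so that $2^{\ell-1}\alpha\ge3$. For $\xi\in F'$, walking inside $F_j$ gives a set $Y_j(\xi)$ of $3\cdot2^{\ell-1}$ reduced words $v$ of length $\ell$ and color $j$, with $\xi v\in F$. Choose it so that three first letters occur, each in $2^{\ell-1}$ of the words.

A \emph{cluster of level $j$} is a set of exactly $9^{L_j'}$ points $\xi\in F'$, together with words $w_\xi$ and a base point $o\in\Omega$. The words use only the colors $0,\dots,j$, have length at most $8^j\ell L_j'$, and satisfy
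\[ o\,w_\xi=\xi,\qquad w_\xi^{-1}w_\zeta\in\cR_j\quad\text{for }\xi\ne\zeta. \]
It will be shown by induction on $j$ that
\begin{equation}\label{eq:claim}
\text{every }Z\subset F'\text{ with }|Z|\ge(j+1)\alpha|F|\text{ contains a cluster of level }j.
\end{equation}
The proposition is the case $j=J$, $Z=F'$.

\medskip
\noindent\emph{Step 1: level zero.} There are at least $9|F|$ pairs $(\xi,v)$ with $\xi\in Z$ and $v\in Y_0(\xi)$. So nine of them have the same endpoint $o=\xi v$. Their words $v$ are distinct, since $o$ and $v$ determine $\xi$. For two of these words, the reduced form of $vv'^{-1}$ is nonempty and has length at most $2\ell$, so it lies in $\cR_0$. It fixes no good tuple, so the nine points $\xi$ are distinct. They form a cluster with $w_\xi=v^{-1}$.

\medskip
\noindent\emph{Step 2: a graph of clusters.} Let $j\ge1$, assume \eqref{eq:claim} for $j-1$, and put $M=9^{L'_{j-1}}$. Remove disjoint clusters of level $j-1$ from $Z$ for as long as possible. Their union $Z'$ has $|Z'|>\alpha|F|$.

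Form a bipartite multigraph with these clusters on the left and a copy of $F$ on the right. For each $\xi\in Z'$ and $v\in Y_j(\xi)$, an edge $(\xi,v)$ joins the cluster of $\xi$ to $\xi v$. There are $3\cdot2^{\ell-1}|Z'|$ edges. Repeatedly delete right vertices of degree at most one and left vertices of degree less than $2^\ell M$. The number of edges removed is at most
\[ |F|+2^\ell|Z'|<3\cdot2^{\ell-1}|Z'|, \]
so a nonempty graph remains. Only its vertices and edges are used below.

At a cluster, at most $2^{\ell-1}M$ edges have a given first letter. So if one first letter is forbidden, at least $2^{\ell-1}M$ edges are still allowed. These start from at least $M/3$ different points of the cluster.

\medskip
\noindent\emph{Step 3: paths.} Start at a point $o$ of one of the clusters. A \emph{move} from the current point $\xi$ is made as follows. Choose a point $\zeta$ of the same cluster that has an allowed edge. By a fixed rule, take one such edge $(\zeta,v)$, and a different edge $(\xi',v')$ at the same right vertex. Move to $\xi'$, and forbid the first letter of $v'$ for the next move only. Nothing is forbidden at the first move.

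Since $\zeta v=\xi'v'$ and the two edges differ, $v\ne v'$. These words have equal length. So the reduced form $c$ of $vv'^{-1}$ begins with the first letter of $v$ and ends with the inverse of the first letter of $v'$. The move is realized by the word $w_\xi^{-1}w_\zeta c$. Because of the forbidden letter, the successive words $c$ along a path concatenate to a reduced word.

Make $2r_j'$ moves. There are at least $(M/3)^{2r_j'}\ge M^{r_j'}=9^{L_j'}$ sequences of choices. Each gives a word $W$ with $oW\in Z$, of length at most
\[ 2r_j'\big(2\cdot8^{j-1}\ell L_{j-1}'+2\ell\big)\le8^j\ell L_j'. \]
Two different sequences first differ in choosing points $\zeta\ne\tilde\zeta$ of one cluster. Cancelling the common beginning of their words gives
\[ W^{-1}\widetilde W=\cdots c^{-1}\,\big(w_\zeta^{-1}w_{\tilde\zeta}\big)\,\tilde c\cdots. \]
Take the letters of color $j$ as the $y_i$ in \eqref{eq:word}. There are at least two and at most $8\ell r_j'$ of them, and all other letters have smaller colors. The only index that can be critical is the displayed one, and its coefficient lies in $\cR_{j-1}$. Hence $W^{-1}\widetilde W\in\cR_j$.

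This element has length at most $2\cdot8^J\ell L$, so it does not fix the good tuple $oW$. That is, $oW\ne o\widetilde W$. Any $9^{L_j'}$ of the endpoints therefore form a cluster of level $j$, which proves \eqref{eq:claim}.
\end{proof}

Put $\Lambda=2\sqrt{\kappa k}=64\sqrt{(J+1)k}$.

\begin{corollary}\label{cor:norm}
Let $B$ be a set of fewer than $9^L$ good tuples. For each $i\le k$, the matrix of $\Sigma_i$ on $\Omega$, restricted to the rows and columns in $B$, has norm at most $\Lambda$.
\end{corollary}
\begin{proof}
No subset of $B$ is dense. So $B$ can be ordered in such a way that each point has fewer than $\kappa$ letters leading to itself or to a later point. Let $O$ be the upper triangular part of the restricted matrix, with the diagonal included. Its row sums are at most $\kappa$ and its column sums are at most $k$. The Schur test gives $\|O\|\le\sqrt{\kappa k}$. The restricted matrix is nonnegative and is bounded entrywise by $O+O^{\mathsf T}$.
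\end{proof}

\section{Upper Bound on the Eigenvalues}\label{sec:eig}

The character bound turns Corollary \ref{cor:norm} into a moment bound in each representation. Write $\tau_\lambda=\chi_\lambda/d_\lambda$, extended linearly to $\mathbb R[\Gamma]$.

\begin{proposition}\label{prop:trace}
Suppose that $k\le n^{\log n}$ and that \eqref{eq:J} holds. With high probability, $\tau_\lambda(\Sigma_i^t)\le3\Lambda^t$ for all $\lambda$, all $i\le k$, and all even $t\ge2$ that satisfy
\begin{equation}\label{eq:t}
t\le\min\Big(n^{1/4},\frac{D_\lambda}{Ab}\Big)\qquad\text{or}\qquad t\le\frac{\min(n^{1-\theta_J},D_\lambda)}{A^Jb^2}.
\end{equation}
\end{proposition}
\begin{proof}
Assume \eqref{eq:short} and the conclusion of Proposition \ref{prop:free}. Write $\Sigma_i^t=\sum_wc_ww$ in $\mathbb R[\Gamma]$. The coefficients are nonnegative, have sum at most $k^t$, and vanish on elements of length greater than $t$.

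\medskip
\noindent\emph{Case 1: $t\le n^{1/4}$.} Either condition in \eqref{eq:t} gives $D_\lambda\ge Abt$. By \eqref{eq:short} and Proposition \ref{prop:char}, each $w\ne1$ in the sum has $|\tau_\lambda(w)|\le e^{-c_0D_\lambda/8}\le k^{-t}$. The Cayley graph of $\Gamma$ is a regular tree, on which $\Sigma_k$ has norm at most $2\sqrt k$. So the coefficient of the identity is at most $(2\sqrt k)^t$. Hence $\tau_\lambda(\Sigma_i^t)\le\Lambda^t+1$.

\medskip
\noindent\emph{Case 2: $t>n^{1/4}$.} Now the second condition in \eqref{eq:t} holds, so $1<bt\le L_J$. Choose the $r_j'$ so that $bt\le L\le2bt$. To do so, take the first $j$ with $L_j\ge bt$. Keep the earlier factors, set $r_j'=\lceil bt/L_{j-1}\rceil$, and set the later factors to one.

Let $q=\lfloor c_0D_\lambda/\log n\rfloor$ and $\delta=n^{-\theta_J/6}$. Since $D_\lambda>n^{1/4}$, rounding loses at most a factor of two in $q$. As $A$ is large,
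\begin{equation}\label{eq:delta}
\delta^q\le e^{-c_0\theta_JD_\lambda/12}\le\exp(-6\cdot8^J\ell b^2t).
\end{equation}
Each element of $\cR$ fixes a proportion at most $\delta^q$ of $\Omega=[n]^q$. The definition of a good tuple involves at most $\exp(4\cdot8^J\ell b^2t)$ elements. Each word permutes $\Omega$. So the proportion of tuples within distance $t$ of a tuple that is not good is at most
\[ e^{bt}\exp(4\cdot8^J\ell b^2t)\,\delta^q\le k^{-t}. \]

For any other tuple $\xi$, the ball of radius $t$ consists of at most $e^{bt}<9^L$ good tuples. By Corollary \ref{cor:norm}, the diagonal entry of $\Sigma_i^t$ at $\xi$ is at most $\Lambda^t$. Every diagonal entry is at most $k^t$. Averaging the diagonal over $\Omega$ gives
\[ \sum_wc_w\Big(\frac{\fix(w)}n\Big)^q\le\Lambda^t+1. \]
By Proposition \ref{prop:char}, $|\tau_\lambda(w)|\le(\fix(w)/n)^q+n^{-q}$. By \eqref{eq:delta}, $k^tn^{-q}\le1$. Hence $\tau_\lambda(\Sigma_i^t)\le\Lambda^t+2$.
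\end{proof}

\begin{corollary}\label{cor:combine}
Under the same hypotheses, suppose that each $\lambda$ in some set of partitions is assigned a nonrandom even $t_\lambda\ge2$ satisfying \eqref{eq:t}. Let $a$ be the constant of Lemma \ref{lem:spread}. Except with probability $o(1)+4k^3\sum_\lambda e^{-at_\lambda/2}$, all these $\lambda$ satisfy
\[ \|T_\lambda\|\le C\sqrt{\frac{J+\log(D_\lambda/t_\lambda)}{k}}. \]
\end{corollary}
\begin{proof}
On the event of Proposition \ref{prop:trace}, the proportion of eigenvalues of $\rho_\lambda(\Sigma_i)$ outside $[-8\Lambda,8\Lambda]$ is at most $3\cdot8^{-t_\lambda}\le e^{-t_\lambda}$, for every $i\le k$. Apply Proposition \ref{prop:ladder} to $X_i=\rho_\lambda(\Sigma_i)$ and to $-X_i$, with $E=8\Lambda$ and $h=e^{-t_\lambda}$. One can take $u=O(1+\log(D_\lambda/t_\lambda))$.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. In either model, for $2\le k\le n^{\log n}$, with high probability every partition $\lambda$ of $n$ satisfies
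\[ \|T_\lambda\|\le|\psi_\lambda|+C\sqrt{\frac{\log\log n+\log k}{k}}. \]
\end{theorem}
\begin{proof}
Assume $k\ge\log\log n$, since otherwise the bound is trivial. Let $J$ be the largest integer with $n^{\theta_J}\ge(\log n)^{C_1}$, where $C_1=6(4\log A+3)$. For large $n$, $1\le J\le4\log\log n$ and $b\le(\log n)^3$, so \eqref{eq:J} holds. By maximality, $n^{\theta_J}\le(\log n)^{4C_1/3}$. Also $D_\lambda\le n\log n$. So there is a constant $C_2\ge2$ such that, with $R=(\log n)^{C_2}$, the second condition in \eqref{eq:t} holds whenever $t\le D_\lambda/R$. Put $K=56A/a$.

\medskip
\noindent\emph{Case 1: $D_\lambda\ge K^2b^2$.} If $D_\lambda\ge R^3$, let $t_\lambda$ be the largest even integer at most $D_\lambda/R$. Otherwise let it be the largest even integer at most $D_\lambda/(Ab)$, which satisfies the first condition in \eqref{eq:t}. For large $n$, both choices give
\[ t_\lambda\ge\frac K{2A}\sqrt{D_\lambda},\qquad\frac{D_\lambda}{t_\lambda}\le(\log n)^{O(1)}. \]
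Since $b\le\sqrt{D_\lambda}$,
\[ k^3e^{-at_\lambda/2}\le e^{3b-14\sqrt{D_\lambda}}\le e^{-11\sqrt{D_\lambda}}. \]
By Lemma \ref{lem:count} and Corollary \ref{cor:combine}, with high probability all these $\lambda$ have $\|T_\lambda\|\le C\sqrt{(\log\log n)/k}$.

\medskip
\noindent\emph{Case 2: $D_\lambda<K^2b^2$.} By Lemma \ref{lem:count}, there are at most $2+e^{11Kb}=k^{O(1)}$ such partitions. Each has $\log\log(3d_\lambda)=O(\log k)$. Apply Theorem \ref{thm:one} to each of them, with $1/\delta=k(2+e^{11Kb})$. Except with probability $1/k$, they all satisfy $\|T_\lambda\|\le|\psi_\lambda|+C\sqrt{(\log k)/k}$.
\end{proof}

Fix $\varepsilon>0$ and take $k=\lceil C_\varepsilon\log\log n\rceil$, with $C_\varepsilon$ large. In the permutation model, the theorem says that with high probability every nontrivial eigenvalue of the walk on $S_n$ lies in $[-\varepsilon,\varepsilon]$. In the involution model the same holds apart from the sign representation. That is, the involutions generate an expander on $A_n$ if $4$ divides $n$, and a bipartite expander on $S_n$ otherwise.

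\begin{theorem}\label{thm:tuples}
Fix $k\ge2$ and $0<\varepsilon<\frac12$. In either model, with high probability,
\[ \|T_\lambda\|\le C\sqrt{\frac{\log(k/\varepsilon)}{k}}\qquad\text{whenever }n-n^{1-\varepsilon}\le\lambda_1<n. \]
This also bounds the absolute value of every nontrivial eigenvalue of the walk on ordered $q$-tuples of distinct points, for all $q\le n^{1-\varepsilon}$.
\end{theorem}
\begin{proof}
Let $J=O(\log(1/\varepsilon))$ be least with $\theta_J\le\varepsilon/2$. For large $n$, \eqref{eq:J} holds and $D_\lambda\le(n-\lambda_1)\log n\le n^{1-\theta_J}$. Let $t_\lambda$ be the largest even integer at most $D_\lambda/(A^Jb^2)$. Then $\log(D_\lambda/t_\lambda)=O(J+\log b)$, and $e^{-at_\lambda/2}\le d_\lambda^{-s}$ for some $s>0$ independent of $n$. Apply Corollary \ref{cor:combine} and Lemma \ref{lem:count}. The permutation representation on $q$-tuples contains $[n]$ once, and all its constituents have $\lambda_1\ge n-q$.
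\end{proof}

\section{Bounds on Mixing and Diameter}\label{sec:mix}

\begin{theorem}\label{thm:cutoff}
Suppose $\log k/\log\log\log n\to\infty$ and $k\le n^{\log n}$. In either model, the walk has cutoff at $t_*=\log_k(n!)$. That is, for fixed $0<\varepsilon<1$, the distance $\|P^{*t}-U_t\|_{TV}$ tends to one if $t\le(1-\varepsilon)t_*$, and tends to zero in probability if $t\ge(1+\varepsilon)t_*$.
\end{theorem}
\begin{proof}
For $t\le(1-\varepsilon)t_*$, the walk is supported on at most $(2k)^t=o(n!)$ permutations. This gives the lower bound.

Let $\beta$ be the last term in Theorem \ref{thm:main}. The hypothesis on $k$ gives $2\beta=k^{-1/2+o(1)}$. By Proposition \ref{prop:ubl}, with high probability
\[
4\|P^{*t}-U_t\|_{TV}^2\le\sum_{d_\lambda>1}d_\lambda^2(2|\psi_\lambda|)^{2t}+n!\,(2\beta)^{2t}.
\]
For $t\ge(1+\varepsilon)t_*$, the last term is at most $(n!)^{-\varepsilon+o(1)}$. The sum tends to zero by Lemma \ref{lem:count}, since $t\to\infty$ and $2|\psi_\lambda|\le d_\lambda^{-c_0/2}$ for large $n$.
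\end{proof}

The diameter bound follows a familiar plan, used for example in \cite{HSZ}: take a power of a short word to get an element of small support, and then conjugate it. The gain is that Theorem \ref{thm:tuples} allows the support to have nearly linear size. The second moment step is of the kind used in \cite{EV}.

\begin{theorem}\label{thm:diam}
Fix $0<\varepsilon<\frac12$ and $k\ge C\log(1/\varepsilon)$, with $C$ a large absolute constant. In the permutation model, with high probability the generated group contains $A_n$ and has diameter at most $n^{1+\varepsilon}$.
\end{theorem}
\begin{proof}
Let $\eta=\min(\varepsilon/2,c_0/16)$ and $q=\lfloor n^{1-\eta}\rfloor$. Condition on $g_1,\dots,g_{k-1}$. With high probability they satisfy \eqref{eq:short}, and by Theorem \ref{thm:tuples} their nontrivial eigenvalues on $q$-tuples lie in $[-\frac12,\frac12]$. Then any $q$-tuple of distinct points is taken to any other by a word of length $O(q\log n)$.

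Let $\phi(\sigma)$ count the pairs of cycles of $\sigma$ whose lengths $m,r$ satisfy
\[ n-q\le m\le n-3q/4,\qquad q/4\le r\le q/2,\qquad r\text{ prime},\qquad r\nmid m. \]
Then $0\le\phi\le4$. Under the uniform distribution, its mean is $\gamma=\sum1/(mr)\ge cn^{-\eta}/\log n$ for some $c>0$. The points outside the two cycles are permuted uniformly, so $\phi$ is orthogonal to the sign character.

Take $n$ distinct reduced words $w_1,\dots,w_n$ in $g_1,g_2$, of length $O(\log n)$. Averaging over $g_k$, the orthogonality relations give
\[ \E\,\phi(g_kw_i)\phi(g_kw_j)=\sum_\lambda\langle\phi,\chi_\lambda\rangle^2\,\tau_\lambda(w_i^{-1}w_j). \]
For $i\ne j$ and $d_\lambda>1$, the last factor has absolute value at most $(n-1)^{-c_0/8}$, by \eqref{eq:short} and Proposition \ref{prop:char}. So $\frac1n\sum_i\phi(g_kw_i)$ has mean $\gamma$ and variance at most $4\gamma(n^{-1}+(n-1)^{-c_0/8})=o(\gamma^2)$. With high probability, some $g_kw_i$ therefore has such a pair of cycles.

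The element $z=(g_kw_i)^m$ has length $O(n\log n)$ and moves between $q/4$ and $q$ points. A conjugate of $z$ is determined by where the conjugator sends these points. So every conjugate of $z$ in $S_n$ has length $O(n\log n)$.

By Proposition \ref{prop:char}, $|\tau_\lambda(z)|\le d_\lambda^{-c_0q/(4n\log n)}$. Let $t$ be the least even integer at least $12n\log n/(c_0q)$. By Fourier inversion and Lemma \ref{lem:count}, a product of $t$ random conjugates of $z$ equals any given even permutation with probability at least $(2-\sum_{d_\lambda>1}d_\lambda^{-1})/n!>0$. Thus every even permutation has length $O(n^{1+\eta}\log^2n)$. If the group has odd elements, they need one more letter.
\end{proof}

\section{Conjectured Bound for Finitely Many Generators}\label{sec:conj}

Each level of Definition \ref{def:R} needs generators that the lower levels have not used. A level only improves the word length from about $n/y$ to about $n/y^{3/4}$, so order $\log\log n$ levels are needed to come near $n$. This is the main obstacle to removing $\log\log n$ from Theorem \ref{thm:main}. The following form of the original problem is therefore left open here.

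\begin{conjecture}
There are $k$ and $c>0$ such that, in either model, with high probability $\|T_\lambda\|\le1-c$ for all $\lambda\ne[n],[1^n]$.
\end{conjecture}

Theorem \ref{thm:tuples} proves this bound for the partitions with $\lambda_1\ge n-n^{1-\varepsilon}$, with $k$ depending only on $\varepsilon$.

\begin{thebibliography}{99}

\bibitem{AW} R. Ahlswede and A. Winter. Strong converse for identification via quantum channels. \emph{IEEE Trans. Inform. Theory} 48, 2002.

\bibitem{AD} D. Aldous and P. Diaconis. Shuffling cards and stopping times. Technical Report 231, Department of Statistics, Stanford University, 1985.

\bibitem{AR} N. Alon and Y. Roichman. Random Cayley graphs and expanders. \emph{Random Structures Algorithms} 5, 1994.

\bibitem{BSS} J. Batson, D. Spielman and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41, 2012.

\bibitem{Bernstein} M. Bernstein. A random walk on the symmetric group generated by random involutions. \emph{Electron. J. Probab.} 23, 2018.

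\bibitem{BG} J. Bourgain and A. Gamburd. Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$. \emph{Ann. of Math.} 167, 2008.

\bibitem{BGGT} E. Breuillard, B. Green, R. Guralnick and T. Tao. Expansion in finite simple groups of Lie type. \emph{J. Eur. Math. Soc.} 17, 2015.

\bibitem{BroderShamir} A. Broder and E. Shamir. On the second eigenvalue of random regular graphs. \emph{Proc. 28th FOCS}, 1987.

\bibitem{Cassidy} E. Cassidy. Random permutations acting on $k$-tuples have near-optimal spectral gap and $k=\mathrm{poly}(n)$. Preprint, 2024.

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. Tropp and R. van Handel. A new approach to strong convergence. arXiv:2405.16026.

\bibitem{DS} P. Diaconis and M. Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} 57, 1981.

\bibitem{DH} C. Dou and M. Hildebrand. Enumeration and random random walks on finite groups. \emph{Ann. Probab.} 24, 1996.

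\bibitem{Eberhard} S. Eberhard. The trivial lower bound for the girth of $S_n$. Preprint, 2017.

\bibitem{EV} S. Eberhard and S.-C. Virchow. The probability of generating the symmetric group. \emph{Combinatorica} 39, 2019.

\bibitem{Erschler} A. Erschler. On isoperimetric profiles of finitely generated groups. \emph{Geom. Dedicata} 100, 2003.

\bibitem{FJRST} J. Friedman, A. Joux, Y. Roichman, J. Stern and J.-P. Tillich. The action of a few permutations on $r$-tuples is quickly transitive. \emph{Random Structures Algorithms} 12, 1998.

\bibitem{HSZ} H. Helfgott, \'A. Seress and A. Zuk. Random generators of the symmetric group: diameter, mixing time and spectral gap. \emph{J. Algebra} 421, 2015.

\bibitem{HO} J. Hermon and S. Olesker-Taylor. Cutoff for almost all random walks on Abelian groups. arXiv:2102.02809.

\bibitem{Kassabov} M. Kassabov. Symmetric groups and expander graphs. \emph{Invent. Math.} 170, 2007.

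\bibitem{LR} Z. Landau and A. Russell. Random Cayley graphs are expanders: a simple proof of the Alon--Roichman theorem. \emph{Electron. J. Combin.} 11, 2004.

\bibitem{LS} M. Liebeck and A. Shalev. Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks. \emph{J. Algebra} 276, 2004.

\bibitem{LMR} S. Lovett, C. Moore and A. Russell. Group representations that resist random sampling. \emph{Random Structures Algorithms} 47, 2015.

\bibitem{Lubotzky} A. Lubotzky. Expander graphs in pure and applied mathematics. \emph{Bull. Amer. Math. Soc.} 49, 2012.

\bibitem{Lulov} N. Lulov. \emph{Random walks on the symmetric group generated by conjugacy classes}. PhD thesis, Harvard University, 1996.

\bibitem{MSP} T. M\"uller and J.-C. Schlage-Puchta. Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks. \emph{Adv. Math.} 213, 2007.

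\bibitem{ST} J. Schneider and A. Thom. Word maps with constants on symmetric groups. \emph{Math. Nachr.} 297, 2024.

\bibitem{Teyssier} L. Teyssier. Cutoff profiles for conjugacy invariant random walks on symmetric groups. arXiv:2605.28770.

\end{thebibliography}

\end{document}
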